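# Joint convergence of KPZ equations to independent directed landscapes: the sharp noise threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wu proved that the KPZ equation at time scale $T$ converges to the directed landscape. We extend this to joint convergence. KPZ equations driven by white noises with correlation $\rho\ge0$ converge to independent landscapes if and only if $T^{1/3}(1-\rho)\to\infty$, and to the same landscape if and only if $T^{1/3}(1-\rho)\to0$. Equations driven by the same noise at two different fixed strengths also converge to independent landscapes. As consequences, the Wiener chaos of the height is concentrated at order $T^{1/3}$, and Brownian last passage times decorrelate beyond the dynamical time $n^{-1/3}$.

## 1. Results

Let $\xi$ be space-time white noise, and let $\mathcal H(s,y;t,x)$ be the narrow wedge solution of
$$\partial_t\mathcal H=\tfrac12\partial_x^2\mathcal H+\tfrac12(\partial_x\mathcal H)^2+\xi .$$
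Put $\beta=(T/2)^{1/3}$ and
$$\mathfrak h^T[\xi](s,y;t,x)=\beta^{-1}\big(\mathcal H(Ts,2\beta^2y;Tt,2\beta^2x)+(t-s)T/24\big).$$
Wu [W, Theorem 1.6] proved that $\mathfrak h^T$ converges in law, locally uniformly, to the directed landscape $L$ of [DOV]. We determine how finely this limit depends on the noise.

### Best previous results

- Himwich and Parekh [HP] proved that $L$ is a black noise and is asymptotically independent of the rescaled driving noise. They conjectured that the Wiener chaos of the height is concentrated at order $T^{1/3}$.
- For Brownian last passage percolation (BLPP) under Ornstein–Uhlenbeck dynamics, Ganguly and Hammond [GH] located the transition for *geodesic overlap* at time $n^{-1/3+o(1)}$, building on Chatterjee [Ch]. Bhatia [Bh] removed the correction and constructed nonconstant subsequential dynamics on the landscape.
- Decorrelation of the *energy* beyond the critical scale is listed as open in [GGH] and in [Bh, Question (4)]. For geometric last passage percolation, noise sensitivity is proved in [A], where the sharp threshold is conjectured.
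- Ganguly, Ginsburg and Himwich [GGH] proved convergence to independent landscapes for a common noise at two inverse temperatures whose *ratio tends to infinity*.

### New results

Write $\xi^\rho=\rho\xi+\sqrt{1-\rho^2}\,\xi''$, where $\xi''$ is an independent white noise.

**Theorem 1.** Let $\rho=\rho_T\in[0,1]$ satisfy $T^{1/3}(1-\rho)\to\lambda\in[0,\infty]$. Consider the pair $(\mathfrak h^T[\xi],\mathfrak h^T[\xi^\rho])$.

1. If $\lambda=\infty$, it converges to two independent directed landscapes. Likewise, finitely many jointly Gaussian white noises whose pairwise correlations satisfy this condition give mutually independent landscapes.
2. If $\lambda=0$, it converges to $(L,L)$.
3. If $0<\lambda<\infty$, the two landscapes in any subsequential limit are neither independent nor almost surely equal.

For $b>0$ let $\xi_b(t,x)=b^{-3}\xi(b^{-4}t,b^{-2}x)$. A change of variables shows that $\mathfrak h^{b^4T}[\xi_b]$ is the rescaled solution, at time scale $T$, of the KPZ equation with noise $b\xi$.

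**Theorem 2.** If $b=b_T$ converges to a limit in $(0,\infty)\setminus\{1\}$, then $(\mathfrak h^T[\xi],\mathfrak h^{b^4T}[\xi_b])$ converges to two independent directed landscapes.

Here $b$ is the ratio of inverse temperatures, which had to diverge in [GGH].

**Corollary 3.** Let $F_T$ be functions of $\xi$ with uniformly integrable squares. Suppose $(F_T,\mathfrak h^T)\Rightarrow(F(L),L)$ with $F(L)$ nonconstant. Let $\mathbb P(N_T=n)$ be the fraction of $\operatorname{Var}F_T$ carried by the $n$th Wiener chaos. Then $T^{-1/3}N_T$ is tight in $(0,\infty)$.

Taking $F_T=\mathfrak h^T(0,0;1,0)$ proves the conjecture of [HP] for the narrow wedge.

The main tool is a rigidity theorem. Call a pair $(L,L')$ of directed landscapes *admissible* if:

**(a)** its law is invariant under space and time translations, and its restrictions to disjoint time strips are independent;

**(b)** for all bounded continuous increasing functions $A,B$ of finitely many landscape values,
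$$0\le\operatorname{Cov}(A(L),B(L'))\le\operatorname{Cov}(A(L),B(L)).$$

Property (b) extends to $L^2$ limits of such functions, which we also call increasing.

**Theorem 4.** Suppose $(L,L')$ is admissible and, for some $c_0>0$,
$$\mathbb E\big(L(0,0;t,0)-L'(0,0;t,0)\big)^2\ge c_0t^{2/3}\qquad\text{for all }t\in(0,1].\tag{H}$$
Then $L$ and $L'$ are independent.

**Corollary 5.** In dynamical BLPP, the rescaled passage time fields at dynamical times $0$ and $t_n$ converge to independent directed landscapes whenever $n^{1/3}t_n\to\infty$. For every limiting dynamics $(L^\tau)$ of [Bh], the pair $(L^0,L^\tau)$ converges to an independent pair as $\tau\to\infty$.

We do not prove uniqueness of the limits in Theorem 1(3), nor the predicted temperature window $|b-1|\asymp T^{-1/6}$.

**Method.** To prove Theorem 4 we telescope over time strips in two ways. One sum expresses a covariance through common near-maximizers with *independent* futures. The other is bounded a priori, and by (H) it controls common near-maximizers with the *same* future. A correlation inequality makes the second kind polynomially more likely, so the covariance must vanish.

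We verify (H) for the KPZ equation by perturbing one dyadic time strip at a time. The fact that finer scales are increasingly subcritical is also exploited, for BLPP, in [Bh]. Our estimate at each scale uses comparison with stationary solutions, in the tradition of [BQS].

## 2. Tools

"BM" means two-sided Brownian motion, with variance $2$ in scaled coordinates and $1$ in unscaled ones. Additive constants are ignored when a profile is called a BM. Set
$$(f\otimes k)(x)=\beta^{-1}\log\int e^{\beta(f(y)+k(y,x))}\,dy .$$
We use the following known facts.

**(K1)** [AJRS, W] The sheets $\mathfrak h^T(s,\cdot;t,\cdot)$ compose under $\otimes$, up to deterministic constants. They satisfy the *quadrangle inequality*: for $x<x'$, the difference $\mathfrak h^T(s,y;t,x')-\mathfrak h^T(s,y;t,x)$ is nondecreasing in $y$. Hence the evolution preserves the ordering of increments of profiles. Translations, reflections and shears act on the noise, so these symmetries hold jointly for correlated noises. The Malliavin derivative at $(t,x)$ of an unscaled log-partition function is the quenched polymer density $p_t(x)\ge0$.

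**(K2)** [CG, CGH; see W, Proposition 5.3] The field $\mathfrak h^T(0,y;t,x)+(x-y)^2/t$ is stationary in $(y,x)$. Its supremum norm and its $1/4$-Hölder seminorm on $[0,1]^2$ have moments of every order. These are bounded uniformly for large $T$ and for $t$ in a compact subset of $(0,\infty)$.

**(K3)** [GRSS, Theorem 1.1] Let $B_1,B_2$ be independent BMs with drifts $\theta_1<\theta_2$. The law of
$$\Big(B_1,\ B_1+\beta^{-1}\log\int_{-\infty}^{\,\cdot}e^{\beta(B_2-B_1)}\Big)$$
is invariant, modulo constants, when both components evolve under the same noise. The second component is a BM with drift $\theta_2$.

**(K4)** [ACQ, BG] If $(a_i)$ is the Airy point process, then
$$\mathbb E\exp\big(-e^{\mathcal H(0,0;T,0)+T/24-s}\big)=\mathbb E\prod_i(1+e^{\beta a_i-s})^{-1}.$$

**(L1)** The landscape is invariant under $1{:}2{:}3$ scaling and satisfies the quadrangle inequality [DOV]. For $t\ge1/2$ it obeys the *shape bound*
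$$|L(0,y;t,x)+(x-y)^2/t|\le\mathsf C\,t^{1/3}\log^2(2+t+|x|+|y|),$$
where $\mathsf C$ has all moments [DOV, Corollary 10.7]. Its evolution preserves BM with drift [MQR]. On compact intervals, the increments of $L(0,0;1,\cdot)$ are absolutely continuous with respect to BM [CH].

**(L2)** [HP, Proposition 3.3] For intervals $I,J$ at distance $d$, the restrictions of $L(0,\cdot;1,\cdot)$ to $I^2$ and $J^2$ have strong mixing coefficient at most $Ce^{-cd^3}$.

**(L3)** [DSV, Theorems 1.1 and 1.2, Lemma 3.3, and the joint convergence theorem] For a geodesic $\gamma$ with deterministic endpoints, the variables $\varepsilon^{-1}|\gamma(t+\varepsilon)-\gamma(t)|^{3/2}$ have uniformly bounded moments. At distinct interior times they converge jointly to i.i.d. variables with a universal mean $\nu>0$. Almost surely, any geodesic that is unique between its endpoints agrees, on each compact interior time interval, with a geodesic between rational points.

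**Brownian maxima.** Let $a$ be a Brownian motion of fixed variance. Let $x_*$ be its maximizer on $W=[0,\Lambda]$, where $\Lambda\ge1$, and put $R=a(x_*)-a$.

**(B1)** (Denisov and Imhof; see [DSV, Section 2].) The variable $x_*/\Lambda$ has the arcsine law. Given $x_*$, the law of $R(x_*+\cdot)$ on $W-x_*$ has a density with respect to a two-sided Bessel-3 process, and this density is uniformly bounded in $L^2$. So an event of Bessel probability $p$ has probability at most $C\sqrt p$. Outside $W$ the increments of $a$ are independent and Brownian.

**(B2)** We have $\sum_i\mathbb P\big(\min_{[i,i+1]\cap W}R\le v\big)\le C(1+v)^2$.

To see (B2), condition on the increments in $[i,i+1]$ and apply the reflection principle on both sides. This bounds the $i$th term by $C(1+v)^2(1+i)^{-1/2}(1+\Lambda-i)^{-1/2}$. In particular $\mathbb E\int_We^{-cR}\le C_c$ for each $c>0$.

**Gaussian identities.** For $A,B\in\mathbb D^{1,2}$ we have the interpolation formula (see [Ch])
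$$\operatorname{Cov}(A(\xi),B(\xi^\rho))=\int_0^\rho\mathbb E\langle DA(\xi),DB(\xi^r)\rangle\,dr.\tag{1}$$
Let $\xi^{\rho,t}$ equal $\xi^\rho$ before time $t$ and $\xi$ afterwards. If $A_n$ is the $n$th chaos component of $A$, then
$$\tfrac12\mathbb E(A(\xi)-A(\xi^\rho))^2=\sum_n(1-\rho^n)\|A_n\|_2^2=(1-\rho)\iint\mathbb E\big[D_{t,x}A(\xi)\,D_{t,x}A(\xi^{\rho,t})\big]dx\,dt.\tag{2}$$
For the last equality, order the $n$ time variables of the kernel of $A_n$. Differentiating in the $j$th one produces the factor $\rho^{j-1}$, and these factors sum to $(1-\rho^n)/(1-\rho)$.

The left side of (2) is nonincreasing in $\rho$ and is at most $(1-\rho)\mathbb E\|DA\|^2$. The same bound holds if only a time strip is perturbed.

**Lemma 6.** For $T\ge1$, $\ \mathbb E\|D\mathcal H(0,y;T,x)\|^2\le CT$.

*Proof.* By shear invariance take $x=y=0$. Let $Z_b=\sum_nb^nZ^{(n)}$ be the chaos series of the partition function with noise $b\xi$, divided by its mean. Put $e(T)=\mathbb E\log Z_1$. Scaling gives $\mathbb E\log Z_b=e(b^4T)$.

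The series converges in every $L^p$, and $Z_b$ has all negative moments [AJRS]. Differentiating at $b=1$ and integrating by parts,
$$4Te'(T)=\mathbb E\Big[Z_1^{-1}\sum_n nZ^{(n)}\Big]=\mathbb E\langle DZ_1,DZ_1^{-1}\rangle=-\mathbb E\|D\mathcal H\|^2.$$
By (K4), $\mathcal H+T/24$ plus an independent Gumbel variable has the law of $\max_i(\beta a_i+\ell_i)$, with i.i.d. logistic $\ell_i$. The mean $m(\beta)$ of this maximum is convex in $\beta$, so $m'(\beta)\ge-C$ for $T\ge1$. Since $e(T)=m(\beta)-T/24+\frac12\log T+\text{const}$, we get $e'(T)\ge-C$. ∎

## 3. Proof of the rigidity theorem

Define
$$G_t(f,g)=\sup_{y,z}\{f(y)+L(0,y;t,z)+g(z)\},$$
$$\mathcal E(A,B)=\operatorname{Cov}(A(L),B(L))-\operatorname{Cov}(A(L),B(L')).$$
The form $\mathcal E$ is bilinear and ignores additive constants. It satisfies $|\mathcal E(A,B)|\le2\|A\|_2\|B\|_2$ and $\mathcal E(A,A)=\frac12\mathbb E(A(L)-A(L'))^2$.

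For deterministic boundary data set
$$C_t(f,g;f',g')=\operatorname{Cov}\big(G_t(f,g)(L),G_t(f',g')(L')\big),\qquad\mathcal E_t(f,f',g)=\mathcal E\big(G_t(f,g),G_t(f',g)\big).$$
Both are nonnegative by (b). Magnifying a time interval of length at most $1$ to unit length preserves admissibility and (H), with the same $c_0$.

### 3.1. A criterion for independence

Let $\bar C=\mathbb E\,C_1(f,g;f',g')$, where $f+|\cdot|$, $f'+|\cdot|$, $g$, $g'$ are independent BMs.

**Lemma 7.** Suppose the first inequality in (b) holds and $\bar C=0$. Then $L(0,\cdot;1,\cdot)$ and $L'(0,\cdot;1,\cdot)$ are independent. The same holds with the laws of the initial and terminal data exchanged.

*Proof.* By the shape bound, $C_1\ge0$ is continuous in the four Brownian paths for the norm $\sup_y|B(y)|/(1+|y|)^{3/4}$. So it vanishes on the support of their law. The support of each path contains the functions $-A\min(|\cdot-y_0|,1)$, normalized to vanish at $0$. Letting $A\to\infty$ shows that every value of the first sheet is uncorrelated with every value of the second.

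Now use Newman's argument [N]. Let $A,B$ be increasing functions of finitely many values, $1$-Lipschitz in each, and let $S_A,S_B$ be the sums of those values. Then $S_A-A$ and $S_B-B$ are increasing. Therefore
$$0\le\operatorname{Cov}(A(L),B(L'))\le\operatorname{Cov}(S_A(L),S_B(L'))=0 .$$
Such functions determine joint laws. ∎

### 3.2. A local lower bound

Let $\mathcal K_K$ be the set of functions with $f(0)=0$ and
$$|f(y)-f(z)|\le K\big[(1\vee|y|\vee|z|)^{1/8}|y-z|^{2/5}+|y-z|\big].$$
Put $\varphi(z)=\min(|z|,|z|^{1/4})$, and note that $\int(\varphi')^2<\infty$.

**Lemma 8.** Under the assumptions of Theorem 4, there are $A\ge1$ and $a,c>0$, depending only on $K$ and $c_0$, with the following property. If $f,f'\in\mathcal K_K$, $g$ is continuous with $g(0)=0$, and $(f\vee f')+g\le a-A\varphi$, then $\mathcal E_1(f,f',g)\ge c$.

*Proof.* Let $h_f(z)=\sup_y\{f(y)+L(0,y;1,z)\}$. We first prove
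$$\inf_{f,f'\in\mathcal K_K}\mathcal E(h_f(0),h_{f'}(0))\ge c(K,c_0)>0.\tag{3}$$

Put $\|\chi\|_*=\sup_z|\chi(z)|/(1+z^2)$ and $\psi=-A_0\min(|\cdot|,1)$. Let $\mathcal U=\{\chi:\chi(0)=0,\ \|\chi-\psi\|_*<a_0\}$. For $\chi\in\mathcal U$,
$$L(0,0;1,0)\le h_\chi(0)\le\sup_y\{\psi(y)+a_0(1+y^2)+L(0,y;1,0)\}.$$
The right side tends to the left side in $L^2$ as $A_0\to\infty$ and $a_0\to0$. By (H) we can therefore fix $A_0,a_0$ so that $\mathcal E(h_\chi(0),h_{\chi'}(0))\ge c_0/4$ for all $\chi,\chi'\in\mathcal U$.

Let $f_\delta$ be the evolution of $f$ by $L$ up to time $1-\delta$, and put
$$\hat f(z)=\delta^{-1/3}\big(f_\delta(\delta^{2/3}z)-f_\delta(0)\big).$$
Condition on the last strip $[1-\delta,1]$ and apply (b). This shows that replacing $L'$ by $L$ on $[0,1-\delta]$ can only decrease $\mathcal E(h_f(0),h_{f'}(0))$. Now condition on the first strip and magnify the last one. We obtain
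$$\mathcal E(h_f(0),h_{f'}(0))\ge\tfrac14c_0\,\delta^{2/3}\,\mathbb P(\hat f,\hat f'\in\mathcal U).\tag{4}$$

Let $\hat w$ be the analogous rescaling of $L(0,0;1-\delta,\cdot)$. We claim that $\sup_{f\in\mathcal K_K}\|\hat f-\hat w\|_*\to0$ in probability as $\delta\to0$.

By the shape bound, the region $|z|\ge\delta^{-2/3}$ contributes $O(\delta)$ to the norms of $\hat f$ and $\hat w$. For $|x|\le1$, all maximizers defining $f_\delta(x)$ lie in $[-M,M]$ with probability tending to $1$ as $M\to\infty$. On that event the increments of both profiles on $[-1,1]$ lie between those of $L(0,-M;1-\delta,\cdot)$ and $L(0,M;1-\delta,\cdot)$. The difference of these last two functions is nondecreasing, with mean slope $4M/(1-\delta)$. Summing over dyadic intervals, its rescaling has expected $\|\cdot\|_*$-norm $O(M\delta^{1/3})$. This proves the claim.

By the absolute continuity in (L1), and because Brownian scaling is mixing, $\hat w$ converges in law to a BM in the norm $\|\cdot\|_*$. A BM charges every ball around $\psi$. So for a fixed small $\delta$, the probability in (4) is bounded below uniformly in $f,f'$. This gives (3).

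Finally, the hypothesis on $g$ gives
$$0\le G_1(f,g)-h_f(0)\le a+\sup_z\{(h_f-f)(z)-(h_f-f)(0)-A\varphi(z)\}.$$
The shape bound and Young's inequality give $\sup_{f\in\mathcal K_K}|h_f(z)-f(z)|\le\mathsf C'(1+|z|)^{1/5}$ with $\mathsf C'\in L^2$. The functions $h_f-f$ are also almost surely equicontinuous at $0$. Hence the right side tends to $0$ in $L^2$, uniformly in $f$, as $a\to0$ and $A\to\infty$. The same holds for $f'$, and (3) finishes the proof. ∎

### 3.3. Proof of Theorem 4

It suffices to prove $\bar C=0$. Lemma 7, applied to magnifications of the pair, then makes the two sheets independent on every strip of length at most $1$. Property (a) and metric composition give independence of the whole landscapes.

Magnify the pair so that time $1$ becomes a large integer $n$. The initial data $f_0,f_0'$ become independent BMs minus $n^{-1/3}|\cdot|$. Let $f_t,f'_t$ be their evolutions by $L$ and $L'$. Below, $g,g'$ are BMs independent of everything else, and $t$ and $x$ are integers.

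Fix $\eta\in(0,1/100)$ and put $q=n^\eta$. Constants may depend on $\eta$ and $c_0$ unless they are called absolute.

**Step 1: two telescoping sums.** We have
$$n^{2/3}\bar C=\sum_{t=0}^{n-1}\mathbb E\,C_1(f_t,g;f'_t,g'),\tag{5}$$
$$\sum_{t=0}^{n-1}\mathbb E\,\mathcal E_m(f_t,f'_t,g)\le Cm\,n^{2/3}\qquad(1\le m\le n).\tag{6}$$

For (5), let $u(t)$ be the expected product of $G_n(f_0,g)(L)$ and $G_n(f_0',g')$. The second factor is computed with $L'$ before time $t$ and an independent landscape afterwards. Then $u(n)-u(0)=n^{2/3}\bar C$. The two backward profiles at time $t+1$ are independent BMs. So conditioning on everything outside $[t,t+1]$ identifies $u(t+1)-u(t)$ with the summand.

For (6), let $v(t)$ be the expected product of $G_{2n}(f_0,g)(L)$ and $G_{2n}(f_0',g)$. The second factor now uses $L'$ before $t$ and $L$ afterwards. The summand equals $v(t)-v(t+m)$, and $|v|\le Cn^{2/3}$ by scaling and Cauchy–Schwarz.

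**Step 2: covariance requires a common near-maximizer.** Define
$$A_x(f)=\{g:\ f+g\le(f+g)(x)+15q^2\text{ on }\mathbb R\},$$
and let $\mathbf P$ denote probability over $g$ alone. We claim that
$$\mathbb E\,C_1(f_t,g;f'_t,g')\le Cq^2\,\mathbb E\sum_{|x|\le n}\mathbf P(A_x(f_t))\,\mathbf P(A_x(f'_t))+Cn^{-9}.\tag{7}$$

By (b) we may compute both variables with the same sheet $L$. The shape bound and Brownian tail bounds show that the following hold outside an event of superpolynomially small probability, for both sets of data.

- We have $f_t(z)\le n^{1/2}-n^{-1/3}|z|/2$, $\ f_t(0)\ge-n^{1/2}$ and $|g(z)|\le n^{1/2}+n^{-1/3}|z|/8$. The maximizers of $f_t+g$ and of $G_1(f_t,g)$ lie in $[-n,n]$.
- We have $|L(0,y;1,z)+(y-z)^2|\le q$ on $[-2n,2n]^2$.
- Both $f_t$ and $g$ oscillate by at most $q$ on every unit interval in $[-2n,2n]$.

For the last item, note that the increments of $f_t$ lie between those of two BMs with drifts $\pm n^{-1/3}$. This holds at time $0$ and is preserved by the evolution.

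On this event, a maximizing pair $(y,z)$ for $G_1(f_t,g)$ satisfies
$$(y-z)^2+\max(f_t+g)-(f_t+g)(z)\le3q+q|y-z|.$$
Hence $G_1(f_t,g)=\max_{x\in\mathcal A}M_x$. Here $\mathcal A$ is the set of $|x|\le n$ at which $f_t+g$ is within $q^2$ of its maximum, and $M_x$ is the supremum restricted to $y,z\in[x-3q,x+3q]$. Define $\mathcal A'$ and $M'_x$ similarly. All variables have polynomially bounded moments, so this replacement has negligible cost.

Condition on the boundary data. Suppose first that $\operatorname{dist}(\mathcal A,\mathcal A')\ge7q$. Newman's argument bounds the covariance of the two maxima by $\sum_{x\in\mathcal A,\,x'\in\mathcal A'}\operatorname{Cov}(M_x,M'_{x'})$, which is negligible by (L2).

Otherwise the oscillation bound gives an $x$ with $g\in A_x(f_t)$ and $g'\in A_x(f'_t)$. The covariance is then at most $Cq^2$ by the shape bound. This proves (7).

**Step 3: many scales are regular.** Let $N_k(f,x)$ be the least $K$ for which $2^{-k}(f(x+4^k\cdot)-f(x))\in\mathcal K_K$. Put $k_*=\lfloor\frac14\log_2n\rfloor$. We claim there is an absolute $K_0$ such that, for each $t$, with probability at least $1-Cn^{-10}$,
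$$\sum_{k=1}^{k_*}\big(N_k(f_t,x)+N_k(f'_t,x)\big)\le K_0k_*\qquad\text{for all }|x|\le n.\tag{8}$$

By the comparison in Step 2 it suffices to treat a BM $B$, since the drift contributes at most $n^{-1/3}2^k\le1$ to $N_k$. Let $4^{j/10}Y_j$ be the sum of the $2/5$-Hölder seminorms of $B$ on the two intervals $4^{j-1}\le\pm(y-x)\le4^j$. The variables $Y_j$, $j\in\mathbb Z$, are i.i.d. with all exponential moments, and
$$N_k(B,x)\le C\sum_j4^{-|j-k|/40}Y_j .$$
Thus $\mathbb E\exp\sum_{k\le k_*}N_k(B,x)\le e^{Ck_*}$. Markov's inequality and a union bound give (8).

In Steps 4 and 5, fix $f=f_t$ and $f'=f'_t$ satisfying (8). Put $E_x=A_x(f)\cap A_x(f')$ and $k_1=\lceil3\log_2q\rceil$.

**Step 4: a common future gains a power of $n$.** We claim there is an absolute $\kappa>0$ with
$$\mathbf P(A_x(f))\,\mathbf P(A_x(f'))\le Cn^{-\kappa}\,\mathbf P(E_x).\tag{9}$$

Write $A_x(f)=\{g-g(x)\le v\}$ with $v=15q^2+f(x)-f$, and define $v'$ likewise. Finite-dimensional Brownian densities are log-supermodular. The four functions theorem [KR] therefore gives
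$$\mathbf P(A_x(f))\,\mathbf P(A_x(f'))\le\mathbf P(E_x)\,\mathbf P(g-g(x)\le v\vee v').$$

By (8), there are $m\ge k_*/4$ indices $k\in[k_1,k_*]$ with $(v\vee v')(x+4^k)\le(1+4K_0)2^k$. For these indices, the variables $2^{-k}(g(x+4^k)-g(x))$ have covariance matrix $2\cdot2^{-|j-k|}$, whose spectrum lies in $[2/3,6]$.

Represent them as $U_k+Z_k$, where the $U_k$ are i.i.d. $N(0,2/3)$ and $Z$ is an independent Gaussian vector with covariance at most $6I$. Then $\mathbf P(|Z|^2>24m)\le e^{-m/2}$. On the complementary event, at least half the coordinates satisfy $|Z_k|\le7$. Hence
$$\mathbf P(g-g(x)\le v\vee v')\le e^{-m/2}+\mathbf P(U_1\le8+4K_0)^{m/2}.$$
This proves (9).

**Step 5: comparison with $\mathcal E$.** By (8), each $x$ has an index $k=k(x)\in[k_1,2k_1]$ with $N_k(f,x)+N_k(f',x)\le K:=K_0/\eta$. Take $A,a,c$ from Lemma 8 for this $K$, and define
$$E_x^*=\{g:\ g+A2^k\varphi(4^{-k}(\cdot-x))\in E_x\}.$$
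The Cameron–Martin norm of this shift does not depend on $k$ or $x$. By Hölder's inequality,
$$\mathbf P(E_x)\le C\,\mathbf P(E_x^*)^{1-\eta}\le Cn^{10\eta}\,\mathbf P(E_x^*)+Cn^{-9}.\tag{10}$$

For large $n$ we have $15q^22^{-k}<\min(a,1)$ and $8^k\le n$. So Lemma 8, translated and rescaled, gives $\mathcal E_{8^k}(f,f',g)\ge c4^k$ whenever $g\in E_x^*$.

If $g\in E_x^*\cap E_{x'}^*$ and $k(x)=k(x')=k$, adding the two defining inequalities gives $|x-x'|<4^k$. Therefore
$$\sum_{|x|\le n}\mathbf 1\{g\in E_x^*\}\le C\sum_{k=k_1}^{2k_1}\mathcal E_{8^k}(f,f',g).\tag{11}$$

**Conclusion.** Combine (5), (7), (9), (10), (11) and then (6):
$$n^{2/3}\bar C\le Cq^2\,n^{-\kappa+10\eta}\,8^{2k_1}n^{2/3}+o(1)\le Cn^{2/3-\kappa+30\eta}+o(1).$$
Choose $\eta<\kappa/30$ and let $n\to\infty$. This gives $\bar C=0$. ∎

## 4. The KPZ equation moves at the critical scale

**Proposition 9.** For every $\lambda>0$, with $\rho=1-\lambda T^{-1/3}$,
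$$\liminf_{T\to\infty}\mathbb E\big(\mathfrak h^T[\xi](0,0;1,0)-\mathfrak h^T[\xi^\rho](0,0;1,0)\big)^2>0.$$

We prove this through (2), by showing that the two polymer densities overlap microscopically. Throughout, $W=[0,\Lambda]$ with $\Lambda\ge1$. The constants in the next two lemmas do not depend on $\Lambda$ or on $\beta\ge1$.

**Lemma 10.** Let $F,g$ be independent BMs. Let $Y\ge0$ be an independent stationary process with $\|\sup_{[0,1]}Y\|_3\le C_0$. There is a variable $\Xi\ge0$ with $\mathbb E\,\Xi\le C(C_0)$ such that:

1. if $k(y,x)\le Y(x)-\frac38(x-y)^2$, then $\max_W(F\otimes k+g)\le\max_W(F+g)+\Xi$;
2. if $k(y,x)\ge-Y(x)$ for $|x-y|\le\frac12$, then $\max_W(F\otimes k+g)\ge\max_W(F+g)-\Xi$.

*Proof.* The processes $a=F+g$ and $d=F-g$ are independent, and
$$F(y)+g(x)=\tfrac12(a(x)+a(y))+\tfrac12(d(y)-d(x)).$$
Let $a_*=\max_Wa$ and $R=a_*-a$. Then $a(y)\le a_*+\Theta+\operatorname{dist}(y,W)^2/4$ for all $y$, where $\mathbb E\Theta\le C$. In case 1, for $x\in W$,
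$$(F\otimes k)(x)+g(x)\le a_*+C+\Theta/2+\tilde Y(x)-R(x)/2,$$
where
$$\tilde Y(x)=Y(x)+\sup_y\{\tfrac12(d(y)-d(x))-\tfrac18(x-y)^2\}.$$
The process $\tilde Y$ is stationary and independent of $R$. Summing over unit intervals and using (B2),
$$\mathbb E\sup_W(\tilde Y-R/2)_+\le C\,\mathbb E\big(1+\sup_{[0,1]}\tilde Y\big)^3\le C.$$

In case 2, evaluate at the maximizer $x_*$ of $a$ and restrict the integral to $|y-x_*|\le\frac12$. The loss is at most $Y(x_*)$ plus the oscillation of $F$ on that interval. This has bounded mean by independence and (B1). ∎

Now use the scaling at a large time scale $\tau$, so that $\beta=(\tau/2)^{1/3}$. Let $S$ be the sheet from scaled time $-2$ to $0$. Let $S'$ be the same sheet with $\xi$ replaced by $\xi^\rho$ during a time interval $J\subset[-2,0]$.

For independent BMs $F,g$, put $f=F\otimes S$ and $f'=F\otimes S'$. Let $\mu,\mu'$ be the probability densities on $W$ proportional to $e^{\beta(f+g)}$ and $e^{\beta(f'+g)}$. Set $u=(1-\rho)\tau^{1/3}$ and assume $u\le1$.

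**Lemma 11.**

1. For bounded $\tau$ and any $J$, $\ \mathbb E\|\mu-\mu'\|_{TV}\to0$ as $u\to0$, uniformly in $\Lambda$.
2. If $J=[-2,-1]$, then $\mathbb E\|\mu-\mu'\|_{TV}\le C(u^\kappa+\tau^{-\kappa}+\Lambda^{-1/2})$ for an absolute $\kappa>0$.

*Proof.* **Step 1: the size of the perturbation.** Lemma 6 gives $\mathbb E(S-S')^2\le Cu$ at each point. Using a grid of mesh $u^{2/5}$ and (K2), the supremum of $|S-S'|$ over a unit square has $L^2$ norm $O(u^{1/10})$. Interpolating with higher moments, its $L^6$ norm is $O(1/M)$, where $M=u^{-\kappa_0}$ for an absolute $\kappa_0>0$.

Put $K=\min(M,\beta)^{1/7}$. Let $S_1$ be the unperturbed sheet from time $-1$ to $0$, and let a bar denote removal of the parabola. Define
$$Y(x)=1+\sup_y\big\{|\bar S(y,x)|+M|S-S'|(y,x)-\tfrac18(x-y)^2\big\}+\sup_{|x'-x|\le2}|\bar S_1(x+K,x')|.$$
Then $2Y$ satisfies the hypothesis of Lemma 10.

Let $w=f'-f$. By (K3), $f+g$ is a Brownian motion; define $x_*$ and $R$ for it as in Section 2. Jensen's inequality gives
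$$F\otimes\big(S+M|S-S'|\big)\ge f+M|w|.$$
Apply Lemma 10(1) to the kernel $S+M|S-S'|+Y(x)$, and Lemma 10(2) to $S$. We obtain
$$M|w(x)|+Y(x)\le R(x)+\Xi\quad\text{on }W,\qquad\mathbb E\,\Xi\le C.\tag{12}$$
In particular,
$$\|\mu-\mu'\|_{TV}\le\int_We^{-\beta R}\big(e^{\beta(R+\Xi)/M}-1\big)\Big/\int_We^{-\beta R}.$$
By (B1) and (B2), this tends to $0$ in probability when $\beta$ is bounded and $M\to\infty$. This proves part 1.

For part 2 we may assume $K$ is large. We discard events of total probability $O(K^{-1/2}+\Lambda^{-1/2})$ and show that $\|\mu-\mu'\|_{TV}\le C/K$ on the rest. Recenter so that $x_*=0$, and put $\ell=K^{-8}$.

**Step 2: localization.** By (B1), (B2) and Markov's inequality we may assume
$$[-2,2]\subset W,\qquad\Xi\le K/10,\qquad\int_We^{-R}\le K,$$
$$R\ge K^{-5}\text{ on }W\setminus[-\ell,\ell],\qquad R\le K/\beta\text{ on }[0,\beta^{-2}].$$
The fourth condition uses that a Bessel-3 process returns below $K^{-5}$ after time $\ell$ with probability $O(1/K)$.

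By (12), the mass of $\mu$ or $\mu'$ outside $[-\ell,\ell]$ is at most
$$K\beta^2\exp\big(\tfrac32K+2\beta K^{-6}-\tfrac14\beta K^{-5}\big)\le C/K,$$
since $\beta K^{-5}\ge\beta^{2/7}\ge K^2$. It remains to show that $\beta w$ oscillates by $O(1/K)$ on $[-\ell,\ell]$.

**Step 3: a steeper profile that is locally parallel to $f$.** At time $-1$, couple the unperturbed profile with a profile of drift $10K$ as in (K3), using an independent BM. Let $f^+$ be the evolution of this second profile by $S_1$.

By (K3), the law of $(f,f^+,g)$ has the representation
$$f^+(x)=f(x)+\beta^{-1}\log\int_{-\infty}^xe^{\beta V}+\text{const},\qquad V(y)=U(y)+10Ky+\tfrac12R(y).$$
Here $U=B-(f-g)/2$, recentered so that $U(0)=0$, with $B$ an independent BM. Thus $U$ is a Brownian motion independent of $f+g$.

By (B1) and the arcsine law we may also assume:

- $|f(y)-f(0)|$, $|R(y)|$ and $|U(y)+R(y)/2|$ are at most $\frac K{10}(1+|y|)$ for all $y$;
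- $V\le K^{-3}$ on $[-\ell,\ell]$;
- $U\ge11K^{-3}$ on a subset of $[-K^{-4},0]$ of measure at least $2K^{-5}$.

Since $R\ge0$ on $W$, we have $V\ge K^{-3}$ on that subset. Hence
$$\operatorname*{osc}_{[-\ell,\ell]}\beta(f^+-f)\le\int_{-\ell}^\ell e^{\beta V}\Big/\int_{-\infty}^{-\ell}e^{\beta V}\le2K^{-3}.\tag{13}$$
For $|x|\le\ell$, the first assumption also gives
$$f^+(x)-f^+(x-1)\ge3K,\qquad f'(x+1)-f'(x)\le K.\tag{14}$$
For the first inequality, bound $\int_{-\infty}^xe^{\beta V}$ below by the integral over $[x-\frac12,x]$, and bound $\int_{-\infty}^{x-1}e^{\beta V}$ above by $e^{\beta(10K(x-1)+3K/10)}$. The second inequality uses (12).

**Step 4: comparison of increments.** Both $f'$ and $f^+$ have the form $h=h_0\otimes S_1$, because the noise after time $-1$ is unperturbed. Let $Q^h_x$ be the probability measure with density proportional to $e^{\beta(h_0(z)+S_1(z,x))}$. Put $\Delta(x,x')=S_1(K,x')-S_1(K,x)$.

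For $x<x'$, the quadrangle inequality gives, as in [W, Lemmas 4.4 and 4.5],
$$\log Q^h_x([K,\infty))\le\beta\big(h(x')-h(x)-\Delta(x,x')\big)\le-\log Q^h_{x'}((-\infty,K]).\tag{15}$$

By (12), $Y(0)\le K/10$. So for $|x|\le\ell$, both $\Delta(x-1,x)$ and $\Delta(x,x+1)$ lie in $[\frac32K,\frac52K]$. Inserting (14) into (15) gives
$$Q_x^{f'}([K,\infty))\le e^{-\beta K/2},\qquad Q_x^{f^+}((-\infty,K])\le e^{-\beta K/2}.$$

Now let $-\ell\le x<x'\le\ell$. Apply the upper bound in (15) to $f'$ and the lower bound to $f^+$. With (13) this yields
$$\beta(w(x')-w(x))\le2K^{-3}+4e^{-\beta K/2}.$$
The law of the model is invariant under reflection of $W$. So the same bound holds for $\beta(w(x)-w(x'))$, outside an event of the same order of probability. This proves part 2. ∎

*Proof of Proposition 9.* By monotonicity in $\rho$ we may take $\lambda$ as small as we wish. Use the scaling at time $T$, write $S=\mathfrak h^T(0,\cdot;1,\cdot)$, and take independent BMs $f_0,g$. Define
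$$\Phi(S)=\beta^{-1}\log\int_We^{\beta(f_0\otimes S+g)}.$$

Fix $t\in[\frac14,\frac34]$. Let $f_t,f'_t$ be the evolutions of $f_0$ under $\xi,\xi^\rho$. Let $g_t$ and $g_t^W$ be the backward evolutions under $\xi$ of $g$ and of $g$ restricted to $W$.

The polymer densities $p,p'$ appearing in (2) are proportional to $e^{\beta(f_t+g_t^W)}$ and $e^{\beta(f'_t+g_t^W)}$. Let $\mu,\mu'$ be the densities on $W$ defined with the BM $g_t$ in place of $g_t^W$.

*The densities $\mu,\mu'$ are close.* Put $\tau_j=2^{-j}tT$ for $j\ge1$, stopping when $\tau_j\in[\tau_*,2\tau_*)$, where $\tau_*$ is a large constant. Perturb, one at a time, the strips at unscaled distance between $\tau_j$ and $2\tau_j$ before time $tT$. Then perturb the remaining strip of bounded length.

At step $j$, Lemma 11(2) applies with $u=\lambda(\tau_j/T)^{1/3}$ and window length $\Lambda(T/\tau_j)^{2/3}$. Lemma 11(1) handles the last strip. Summing the geometric series gives, uniformly in $t$,
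$$\mathbb E\|\mu-\mu'\|_{TV}\le C(\lambda^\kappa+\tau_*^{-\kappa}+\Lambda^{-1/2})+o(1).\tag{16}$$

*The density $p$ dominates $\mu/4$ away from $\partial W$.* The factor $e^{\beta(g_t^W-g_t)(x)}$ is the quenched probability that the polymer from $(t,x)$, with terminal data $g$, ends in $W$. The probability that it ends to the right of $\Lambda$ is nondecreasing in $x$. At $x=\Lambda-k$, this probability has a law independent of $\Lambda$, and by (K2) it tends to $0$ as $k\to\infty$, uniformly in $T$ and $t$. The left end is symmetric. So for large $k$, with high probability, the factor is at least $\frac12$ throughout $[k,\Lambda-k]$.

Put $a=f_t+g_t$. Enlarging $W$ to $(-\infty,\Lambda]$ and using (K2) gives
$$\int_\Lambda^\infty e^{\beta(f_t+g_t^W)}\le e^{\beta(a(\Lambda)+\Theta)},$$
with $\Theta$ tight uniformly in $T,t,\Lambda$. A similar bound holds on the left. By (B1), $\int_We^{\beta a}\ge e^{\beta(\max_Wa-\Theta')}$ with $\Theta'$ tight.

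Since $\max_Wa-\max(a(0),a(\Lambda))\to\infty$ in probability as $\Lambda\to\infty$, the normalizing constant of $p$ is at most twice that of $\mu$ with high probability. Thus $p\ge\mu/4$ on $[k,\Lambda-k]$. Likewise $p'\ge\mu'/4$ there.

*Overlap.* Apply (B1) and (B2) in unscaled coordinates. For a large constant $r$, the interval $I$ of unscaled length $r$ centered at the maximizer of $a$ has $\mu(I)\ge\frac34$ with high probability. By the arcsine law, it lies in $[k,\Lambda-k]$ with high probability when $\Lambda$ is large.

Fix $r,k,\Lambda,\tau_*$ large and $\lambda$ small. For large $T$, with probability at least $\frac12$, all these events occur and $\|\mu-\mu'\|_{TV}\le\frac14$. Then $\int_I\mu\wedge\mu'\ge\frac12$, and Cauchy–Schwarz gives $\int pp'\ge1/(64r)$ in unscaled coordinates.

Let $S'$ be the sheet for $\xi^\rho$. Apply (2) to $\beta\Phi$, conditionally on $f_0$ and $g$:
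$$\mathbb E(\Phi(S)-\Phi(S'))^2\ge c\,\beta^{-2}\lambda T^{-1/3}\,T\ge c'\lambda.\tag{17}$$

Suppose the proposition fails along a subsequence. As in Step 1 of Lemma 11, there are $M\to\infty$ such that the supremum of $M|S-S'|$ over a unit square is bounded in $L^6$. Jensen's inequality gives
$$|\Phi(S')-\Phi(S)|\le M^{-1}\big(\Phi(S+M|S-S'|)-\Phi(S)\big).$$
The bracket is bounded in $L^2$ by (K2). This contradicts (17). ∎

## 5. Proofs of Theorem 1 and the corollaries

*Proof of Theorem 1.* By Wu's theorem the pairs are tight, and every subsequential limit $(L,L')$ consists of two directed landscapes. Property (a) is inherited from the noise. For smooth increasing $A,B$, the integrand in (1) is nonnegative, and this gives (b). By (K2), second moments converge.

Suppose $\lambda=\infty$. For fixed $t\in(0,1]$, eventually $1-\rho\ge(tT)^{-1/3}$. Monotonicity in $\rho$ and Proposition 9 at time $tT$ give (H), with $c_0$ independent of $t$. Theorem 4 shows that $L$ and $L'$ are independent.

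With several noises, the limits are therefore pairwise independent. Increasing functions of the whole family are nonnegatively correlated, by Pitt's theorem [P]. Newman's argument from Lemma 7 then gives mutual independence.

Suppose $\lambda<\infty$. By (2) and Lemma 6,
$$\mathbb E\big(L(s,y;t,x)-L'(s,y;t,x)\big)^2\le C\lambda(t-s).$$
For $\lambda=0$ this gives $L=L'$. For $\lambda>0$ it rules out independence, which would make the left side a positive multiple of $(t-s)^{2/3}$ for all small $t-s$. Proposition 9 rules out $L=L'$. ∎

*Proof of Corollary 3.* We have $\mathbb E\rho^{N_T}=\operatorname{Corr}(F_T(\xi),F_T(\xi^\rho))$. By Theorem 1, this tends to $0$ whenever $T^{1/3}(1-\rho)\to\infty$, and to $1$ whenever $T^{1/3}(1-\rho)\to0$. The first statement prevents mass of $T^{-1/3}N_T$ from escaping to $0$. The second prevents escape to $\infty$. ∎

*Proof of Corollary 5.* The marginals converge by [DOV]. The Malliavin derivative of a passage time is the indicator of its geodesic. So subsequential limits are admissible, exactly as above. Rescaled passage times have bounded fourth moments [LR].

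By [Bh, Theorem 1], there is $a_0>0$ such that, for large $n$, the passage time from $(0,0)$ to $(n,n)$ changes by at least $cn^{2/3}$ in mean square over dynamical time $a_0n^{-1/3}$. Apply this at size $\lfloor tn\rfloor$ and use monotonicity in the dynamical time. This gives (H), so Theorem 4 proves the first assertion. The second follows from the first by a diagonal argument. ∎

## 6. Proof of Theorem 2

Let $(L,\tilde L)$ be a subsequential limit. It has stationary, independent increments in time, and it satisfies the first inequality in (b) by (1).

Take independent boundary data: $f,\tilde f$ are BMs, and $g,\tilde g$ are BMs minus $|\cdot|$. By Lemma 7 it suffices to show that the averaged covariance $\bar C$ for these data vanishes. Other strip lengths follow on replacing $T$ by $tT$.

Let $\Phi,\tilde\Phi$ be the two scaled free energies on $[0,1]$ with these data. By (K2) they converge to the corresponding variables $G_1$, with bounded moments. Since $G_{1-\delta}\to G_1$ in $L^2$, it is enough to prove
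$$\mathbb E\operatorname{Cov}(\Phi,\tilde\Phi\mid\mathcal G)\to0$$
for each fixed $\delta>0$. Here $\mathcal G$ is generated by the data and by the noise after time $(1-\delta)T$. Below, only the noise before that time is perturbed.

**Reduction to an overlap.** Take $\rho=1-\lambda_TT^{-1/3}$ with $\lambda_T\to\infty$. By (1),
$$\mathbb E\operatorname{Cov}(\Phi,\tilde\Phi\mid\mathcal G)\le\mathbb E\operatorname{Cov}\big(\Phi(\xi),\tilde\Phi(\xi^\rho)\mid\mathcal G\big)+C\lambda_TO_T,$$
where
$$O_T=\sup_{r\in[0,1]}\frac1T\int_0^{(1-\delta)T}\mathbb E\int p_t(x)\,\tilde p^{\,r}_t(x)\,dx\,dt.$$
Here $p_t$ and $\tilde p_t^{\,r}$ are the unscaled polymer densities for the noises $\xi$ and $b\xi^r$.

By Cauchy–Schwarz in the chaos expansion, the first term is at most $C\big(\mathbb E\operatorname{Cov}(\Phi(\xi),\Phi(\xi^\rho)\mid\mathcal G)\big)^{1/2}$. This tends to $0$ by Theorem 1. Since $\lambda_T$ may grow arbitrarily slowly, it remains to prove $O_T\to0$.

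**A moment bound.** In unscaled coordinates, $g$ is a BM minus $\theta|\cdot|$, with $\theta\asymp T^{-1/3}$. Let $(g^-,g^+)$ be the pair in (K3) with drifts $(-\theta,\theta)$. The formula in (K3) shows that the increments of $g^+$ to the left of any point are independent of the increments of $g^-$ to its right.

We may therefore realize $g$ as $g^+$ on $(-\infty,0]$ and $g^-$ on $[0,\infty)$. Its increments lie between those of $g^-$ and $g^+$, and this persists under the backward evolution. Writing $a^\pm=f_t+g_t^\pm$, we get
$$\frac1{p_t(x)}\ge\int_{-\infty}^xe^{a^+(y)-a^+(x)}dy+\int_x^\infty e^{a^-(y)-a^-(x)}dy.$$
The two integrals are independent. By Dufresne's identity they are reciprocals of $\mathrm{Gamma}(\theta)$ variables $\Gamma_1,\Gamma_2$. Thus $p_t(x)\le\sqrt{\Gamma_1\Gamma_2}$ and $\mathbb E\,p_t(x)^5\le C\theta^2\le CT^{-2/3}$.

By (K2), $\mathbb E\int_{|x|\ge kT^{2/3}}p_t\le C_\delta k^{-4}$ for $t\le(1-\delta)T$. Applying Cauchy–Schwarz on intervals of length $T^{2/3}$ and summing gives $\mathbb E\int p_t^3\le C_\delta$. The same bound holds for $\tilde p_t^{\,r}$. Consequently
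$$\mathbb E\int p_t\tilde p_t^{\,r}\le C_\delta\Big(\mathbb E\int\sqrt{p_t\tilde p_t^{\,r}}\Big)^{1/2}.\tag{18}$$

**The limiting geodesics do not overlap.** Take any sequence $r=r_T$, and pass to a further subsequence along which the two landscapes converge jointly. Let $\gamma,\tilde\gamma$ be the limiting geodesics for the given boundary data. They are unique, because at each rational time their position maximizes a BM plus an independent function.

Write $b$ for the limit of $b_T$. In the first equation's scaled coordinates, the two polymer measures at scaled time $t$ converge to point masses at $\gamma(t)$ and $b^{2/3}\tilde\gamma(t)$. By (18), it suffices to show that
$$E=\{t\in[\delta',1-\delta]:\gamma(t)=b^{2/3}\tilde\gamma(t)\}$$
is almost surely Lebesgue null, for every $\delta'>0$.

Put $X_\varepsilon(t)=\varepsilon^{-1}|\gamma(t+\varepsilon)-\gamma(t)|^{3/2}$, and define $\tilde X_\varepsilon$ likewise. By (L3), their $L^2([\delta',1-\delta])$ norms are tight. Also by (L3), their integrals over each subinterval converge in probability to $\nu$ times its length. Approximating by finite unions of intervals extends this convergence to the random set $E$.

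Now $X_\varepsilon(t)=b\tilde X_\varepsilon(t)$ whenever both $t$ and $t+\varepsilon$ lie in $E$, and $|E\setminus(E-\varepsilon)|\to0$. Hence $\nu|E|=b\nu|E|$. Since $b\ne1$, we conclude that $|E|=0$. Therefore $O_T\to0$. ∎
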